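\documentclass{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dfn}[1]{\emph{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Calabi-Yau and K\"ahler-Einstein metrics\\ on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that on every Stein manifold the complex Monge-Amp\`ere equation has smooth global solutions for any smooth positive right-hand side, and that its local solutions obey Runge's approximation theorem. Thus, if completeness is not required, the Calabi conjecture holds on all Stein manifolds; in particular, a Ricci-flat K\"ahler metric exists if and only if the real first Chern class vanishes. We also prove that every Stein manifold is K\"ahler-Einstein with positive Einstein constant, and hence the reduction of a Calabi-Yau cone. As an application, we approximate the Calabi-Yau metric defined near a contact hypersurface by a generalized Killing spinor with metrics defined on the whole exterior of the hypersurface.
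\end{abstract}
\vskip5pt\centerline{\small\textbf{MSC classification}: 32Q25; 32W20, 32E30, 53C25.}

\centerline{\small\textbf{Keywords}: Stein manifold, Calabi-Yau, Runge approximation, Einstein-Sasaki.}
\sloppy

\section*{Introduction}
A real hypersurface in a Calabi-Yau manifold inherits a generalized Killing spinor, and real analytic structures of this kind can be thickened back to Calabi-Yau manifolds \cite{ContiSalamon,ContiFino}. Conti and Fino \cite{ContiFino} singled out the case in which the structure is contact, which extends Einstein-Sasaki geometry, and showed that the Calabi-Yau metric can then be placed on the symplectic cone. Their metric comes from the Cartan-K\"ahler theorem, and it is only defined on a thin neighbourhood of the hypersurface. The contact condition makes the hypersurface strictly pseudoconvex, so in complex analytic terms the role of the cone is played by the end of a Stein manifold, or of a resolution of a Stein space with finitely many singular points. This leads to two global questions. Does a Stein manifold with vanishing first Chern class carry a Ricci-flat K\"ahler metric? And how much of a given local metric can a global one retain?

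For compact K\"ahler manifolds the existence problem is settled by Yau's theorem \cite{Yau}. On Stein manifolds, Ricci-flat metrics have been constructed when a model at infinity is available \cite{TianYau,ConlonHein} or when there is a large symmetry group \cite{Stenzel,Bielawski}; for K\"ahler-Einstein metrics with negative constant there is the theory of Cheng and Yau \cite{ChengYau}. On a relatively compact domain one can solve the Dirichlet problem for the complex Monge-Amp\`ere equation \cite{CKNS,GuanLi}. However, the equation has no purely interior estimates \cite{Blocki,He}, so this does not give a solution on the union of an increasing sequence of domains. Pluripotential theory provides weak solutions under global assumptions on the domain and on the right-hand side \cite{Cegrell,Kolodziej}. In complex dimension one the equation is linear, and the difficulty is overcome by Runge approximation \cite{Malgrange}. To our knowledge, neither the existence question nor the approximation question has been answered for general Stein manifolds of higher dimension.

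\medskip
In this paper we answer both. Our main result is a Runge theorem for the complex Monge-Amp\`ere equation (Theorem~\ref{thm:Runge}). On a Stein manifold, it says that every solution defined near a holomorphically convex compact set is a $C^\infty$ limit of global solutions. We deduce that the equation
\[(\chi+\ddb u)^n=e^{-\lambda u}\mu\]
has a smooth global solution on every Stein manifold, for every closed real $(1,1)$-form $\chi$, every volume form $\mu$ and every $\lambda\geq0$ (Theorem~\ref{thm:Existence}). There is no condition on the topology or on the growth of the data. Consequently, one can prescribe both the K\"ahler class and the Ricci form; every holomorphic volume form is parallel for a metric with holonomy $\SU(n)$; and every Stein manifold has a K\"ahler-Einstein metric with positive constant (Corollary~\ref{cor:Calabi}). The Ricci form can also be prescribed on K\"ahler manifolds that are only strictly pseudoconvex at infinity (Corollary~\ref{cor:OneConvex}).

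The metrics we obtain are not complete in general, and this cannot be avoided. For instance, a bounded domain in $\C^n$ has no complete Ricci-flat K\"ahler metric, by the Liouville theorem of \cite{Yau:Harmonic}. The approximation theorem is also specific to the complex setting, since entire convex solutions of the real equation $\det D^2u=1$ are quadratic \cite{Pogorelov}.

The proof extends a solution across one small cap at a time, following the bumping method of Grauert (see \cite{Forstneric}); this reduction occupies Section~\ref{sec:Caps}. The new step is in Section~\ref{sec:Shears}. We extend the solution over the cap as a mere plurisubharmonic function, and compose it with a volume-preserving shear that is close to the identity on one side of the cut and very large on the other. The resulting metric makes the cap so thin that the solution of the Dirichlet problem barely feels its presence. Shears are a standard tool in the theory of automorphisms of $\C^n$ \cite{Andersen}, and the distortion of a metric by a holomorphic function that is small on one set and large on another goes back to the construction of minimal surfaces in \cite{JorgeXavier}. The deep analytic inputs are the existence theorem of Guan and Li \cite{GuanLi} and the regularity theorem of Savin \cite{Savin}.

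In the last section we construct a Ricci-flat metric on $\C^n$ that approximately contains all local ones, obtain an Einstein-Sasaki structure over every Stein manifold, and return to the metrics of Conti and Fino.

\section{Stable solutions}
\label{sec:Stable}
Throughout the paper, $X$ is a connected, non-compact complex manifold of dimension $n\geq2$. We fix a closed real $(1,1)$-form $\chi$, a positive volume form $\mu$, both smooth, and a constant $\lambda\geq 0$. For a smooth real function $u$ on an open subset of $X$ we write $\omega_u=\chi+\ddb u$, and we say that $u$ is a \dfn{solution} if
\begin{equation}
\label{eqn:MA}
\omega_u>0,\quad \omega_u^n=e^{-\lambda u}\mu .
\end{equation}
We say that $u$ is a \dfn{strict subsolution} if $\omega_u>0$ and $\omega_u^n>e^{-\lambda u}\mu$.

On a coordinate ball $\chi$ has a potential. Whenever we work on such a ball we add this potential to the unknown, so that \eqref{eqn:MA} becomes
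\begin{equation}
\label{eqn:MALocal}
\det(u_{j\bar k})=e^{-\lambda u}m(z),
\end{equation}
with $u$ strictly plurisubharmonic and $m$ a smooth positive function.

Let $\Ric(\mu)$ be the Ricci form of $\mu$; locally, it is $-\ddb$ of the logarithm of the density of $\mu$. Then a solution of \eqref{eqn:MA} satisfies
\begin{equation}
\label{eqn:Ricci}
\Ric(\omega_u)=\Ric(\mu)+\lambda\,\ddb u .
\end{equation}

Given $u$ with $\omega_u>0$, let $\Delta_uh$ be the trace of $\ddb h$ with respect to $\omega_u$. Applying the inequality $\log a\leq a-1$ to the eigenvalues, we see that
\begin{equation}
\label{eqn:Concavity}
\log\frac{\omega_{u+h}^n}{\omega_u^n}\leq\Delta_uh\quad\text{whenever }\omega_{u+h}>0 .
\end{equation}
A solution $u$ will be called \dfn{stable} if there is a smooth function $b$ on its domain such that
\begin{equation}
\label{eqn:Stable}
b>0,\quad \Delta_ub+\lambda b<0 .
\end{equation}
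When $\lambda=0$ this is no restriction. Indeed, on a relatively compact open subset with smooth boundary one can solve $\Delta_ub=-1$ with zero boundary values, so a solution defined near a compact set is stable on a smaller neighbourhood.

\begin{lemma}
\label{lemma:Maximum}
Let $u$ be a stable solution, let $b$ satisfy \eqref{eqn:Stable}, and let $L$ be a compact subset of their domain, on which $b_0\leq b\leq1$ for some constant $b_0>0$.
\begin{enumerate}
\item For all small $\varepsilon>0$, the function $u-\varepsilon b$ is a strict subsolution near $L$.
\item If $u'$ is continuous on $L$ and a solution in its interior, then
\[\max_L\,(u'-u)^+\leq b_0^{-1}\max_{\partial L}\,(u'-u)^+ .\]
\end{enumerate}
\end{lemma}
\begin{proof}
For small $\varepsilon$ we have
\[\log(\omega_{u-\varepsilon b}^n/\omega_u^n)=-\varepsilon\Delta_ub+O(\varepsilon^2)>\varepsilon\lambda b\]
on $L$, which is the first statement.

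For the second, set $h=u'-u$. By \eqref{eqn:MA} and \eqref{eqn:Concavity}, $\Delta_uh+\lambda h\geq0$. Suppose that $h/b$ attains a positive maximum $c$ at an interior point. Then $h-cb$ has a maximum equal to zero at that point, whereas $(\Delta_u+\lambda)(h-cb)>0$, which is absurd. Hence a positive maximum of $h/b$ can only be attained on $\partial L$.
\end{proof}

We shall use the following theorem of Guan and Li \cite[Theorem~1.1]{GuanLi}. Let $\overline D$ be a compact Hermitian manifold with smooth boundary, not necessarily pseudoconvex, and let $\psi$ be a smooth positive function on $\overline D\times\R$. Suppose that $v\in C^\infty(\overline D)$ satisfies $\omega_v>0$ and $\omega_v^n\geq\psi(\cdot,v)\mu$. Then there is a function $u\in C^\infty(\overline D)$ such that $\omega_u>0$, $\omega_u^n=\psi(\cdot,u)\mu$, and $u=v$ on $\partial D$.

\begin{proposition}
\label{prop:Dirichlet}
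Let $D\subset X$ be a relatively compact open set with smooth boundary, and let $v\in C^\infty(\overline D)$ be a strict subsolution on $\overline D$. Then there is a solution $u\in C^\infty(\overline D)$ with $u=v$ on $\partial D$ and $u>v$ in $D$. This solution is stable in $D$.
\end{proposition}
\begin{proof}
Choose $a>1$ such that $\omega_v^n>ae^{-\lambda v}\mu$ on $\overline D$, and a smooth function $f\colon\R\to(0,a)$ such that $f(r)=e^{-\lambda r}$ for $r\geq0$. The theorem just quoted, applied on each component of $D$, gives a function $u$ with
\[\omega_u>0,\quad \omega_u^n=f(u-v)e^{-\lambda v}\mu,\quad u|_{\partial D}=v|_{\partial D}.\]
In particular $\omega_u^n<\omega_v^n$. At an interior minimum of $u-v$ we would have $\omega_u\geq\omega_v$, so there is no such minimum, and $b=u-v$ is positive in $D$. Therefore $u$ satisfies \eqref{eqn:MA}. Finally, \eqref{eqn:Concavity} gives
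\[\lambda b<\log(\omega_v^n/\omega_u^n)\leq-\Delta_ub .\qedhere\]
\end{proof}

Although there are no interior estimates in general, they do hold in a uniform neighbourhood of a given smooth solution.
\begin{lemma}
\label{lemma:Savin}
If a sequence of solutions on an open set converges uniformly to a solution $u$, then it converges in $C^\infty$ on compact subsets.
\end{lemma}
\begin{proof}
On a coordinate ball, the difference $h$ between a solution and $u$ satisfies $\mathcal{F}(D^2h,h,z)=0$, where
\[\mathcal{F}(S,r,z)=\bigl({\det}_+(u_{j\bar k}+S_{j\bar k})\bigr)^{1/n}-\bigl(e^{-\lambda r}\det(u_{j\bar k})\bigr)^{1/n}.\]
Here $(S_{j\bar k})$ is the Hermitian part of the real symmetric matrix $S$, and $\det_+$ is the determinant on positive matrices, extended by zero. The operator $\mathcal F$ is non-decreasing in $S$, it vanishes for $(S,r)=(0,0)$, and it is smooth and uniformly elliptic for $(S,r)$ near $(0,0)$. For operators with these properties, Savin's theorem \cite[Theorem~1.1]{Savin} states that a solution with sufficiently small supremum norm has $C^{2,\alpha}$ norm below any given bound on the ball of half the radius. The statement now follows from the Schauder estimates.
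\end{proof}

\section{Caps}
\label{sec:Caps}
In this section we show that a large compact set can be cut down to a neighbourhood of a small one by finitely many operations of a very simple kind. The argument is arranged so that the critical points of an exhaustion function need no separate treatment.

By a \dfn{ball} we mean an open set $U\subset X$ together with a biholomorphism $z=(z_1,\dotsc,z_n)$ from $U$ to $\{|z|<2\}\subset\C^n$. We write $x=\re z_1$, and define the \dfn{cap} of $U$ as the open set
\[C_U=\{|z|<1,\ x>0\}.\]
We say that $U$ \dfn{cuts} a compact set $A\subset X$ if $x<0$ on $A\cap\{|z|=1\}$. In this case $U$ also cuts every compact subset of $A$.

\begin{lemma}
\label{lemma:Peak}
Let $Y\subset X$ be compact, and let $\varphi$ be a smooth, strictly plurisubharmonic function near a point $p\in Y$ such that $\varphi|_Y$ has a local maximum at $p$. Then every neighbourhood of $p$ contains a ball $U$ that cuts $Y$ and satisfies $C_U\cap Y\neq\emptyset$.
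\end{lemma}
\begin{proof}
We first pass to a point where the differential does not vanish. Take coordinates centred at $p$, and let $B$ be a small closed Euclidean ball around $p$. Subtracting from $\varphi$ a small multiple of the squared norm, we can assume that $p$ is the only maximum point of $\varphi$ on $Y\cap B$. The Laplacian of $\varphi$ is positive, so up to shrinking $B$ there is a constant real vector field $e$ such that $\partial_e^2\varphi>0$ on $B$. Set $\ell=\partial_e\varphi$.

For small $\varepsilon>0$, the two functions $\varphi\pm\varepsilon\ell$ are strictly plurisubharmonic on $B$, and the maximum of $\varphi+\varepsilon|\ell|$ on $Y\cap B$ is attained at a point $q$ in the interior of $B$. Choose the sign so that $\pm\ell(q)\geq0$, and set $\psi=\varphi\pm\varepsilon\ell$. Then $\psi|_Y$ has a local maximum at $q$, and
\[\pm\partial_e\psi(q)=|\ell(q)|+\varepsilon\,\partial_e^2\varphi(q)>0 .\]

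Since $d\psi(q)\neq0$, the holomorphic part of the second order Taylor polynomial of $\psi$ at $q$ can be used as a coordinate. We obtain holomorphic coordinates $z$ centred at $q$ such that $\psi\geq\psi(q)+\re z_1+c|z|^2$ near $q$, with $c>0$. After a dilation, which changes the constant $c$, the coordinates are defined on $\{|z|<3\}$, this set is as small as we like, and it meets $Y$ inside $\{\re z_1\leq-c|z|^2\}$. Now replace $z_1$ with $z_1+a$, where $0<a<\min(1/2,c/4)$. The resulting ball cuts $Y$, and its cap contains $q$.
\end{proof}

A non-empty compact set $K\subset X$ will be called \dfn{plurisubharmonically convex} if for every $y\notin K$ there is a smooth plurisubharmonic function $\varphi$ on $X$ with $\varphi(y)>\max_K\varphi$. Holomorphically convex compact sets have this property, and so do the sublevel sets of a smooth plurisubharmonic exhaustion.

\begin{proposition}
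\label{prop:Caps}
Let $K\subset X$ be plurisubharmonically convex, and let $\rho$ be a smooth plurisubharmonic exhaustion of $X$ that is strictly plurisubharmonic outside $K$. Let $O$ be a neighbourhood of $K$, and let $A_0=\{\rho\leq R\}$ contain $K$. Then there are balls $U_1,\dotsc,U_r$, whose closures do not meet $K$, and compact sets $A_1,\dotsc,A_r$ such that
\[U_j\text{ cuts }A_{j-1},\quad A_j=A_{j-1}\setminus C_{U_j},\quad A_r\subset O .\]
Moreover, each $A_j$ is the zero set of a continuous, non-negative plurisubharmonic function on $X$.
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the family of all compact sets obtained from $A_0$ by removing finitely many caps in this way. The sequence of removals that produces one member of $\mathcal A$ can be applied to any other member, so $\mathcal A$ is closed under finite intersections. Let $Y\supset K$ be the intersection of all its members. By compactness, it suffices to prove that $Y=K$.

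Suppose that $y\in Y\setminus K$, and choose a smooth plurisubharmonic function $\varphi$ with $\varphi(y)>\max_K\varphi$. Adding a small multiple of $\rho$, we can assume that $\varphi$ is strictly plurisubharmonic outside $K$. The maximum of $\varphi|_Y$ is attained outside $K$, so Lemma~\ref{lemma:Peak} gives a ball $U$, with closure disjoint from $K$, that cuts $Y$ and whose cap meets $Y$. The compact set $\{|z|=1,\ x\geq0\}$ is disjoint from $Y$, and hence from some $A\in\mathcal A$. Then $U$ cuts $A$, and $A\setminus C_U$ is a member of $\mathcal A$ that does not contain $Y$. This is a contradiction.

For the last statement, $A_0$ is the zero set of $(\rho-R)^+$. Suppose that $A$ is the zero set of a function $\sigma$ of the required type, and that $U$ cuts $A$. For a large constant $c$ we have $c\sigma>x$ on $\{|z|=1\}$. Thus, the function equal to $\max(c\sigma,x)$ on $\{|z|\leq1\}$ and to $c\sigma$ elsewhere is continuous, non-negative and plurisubharmonic, and its zero set is $A\setminus C_U$.
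\end{proof}

The last property will be used through the following standard extension.
\begin{lemma}
\label{lemma:Extension}
Let $P\subset\{|z|\leq1\}\subset\C^n$ be the zero set of a continuous, non-negative plurisubharmonic function on $\{|z|<2\}$, and let $w$ be smooth and strictly plurisubharmonic near $P$. Then there is a smooth function $\tilde w$ on $\C^n$, bounded from below and equal to $w$ near $P$, such that
\[\kappa^{-1}I\leq(\tilde w_{j\bar k})\leq\kappa I\]
on $\C^n$ for some constant $\kappa$.
\end{lemma}
\begin{proof}
Let $\beta$ be a cutoff function, compactly supported in the domain of $w$ and in $\{|z|<2\}$, and equal to $1$ on an open neighbourhood $O$ of $P$. The set $P$ coincides with its plurisubharmonic hull in $\{|z|<2\}$. By \cite[Theorem~2.6.11]{Hormander}, there is a smooth, strictly plurisubharmonic function $\varphi$ on $\{|z|<2\}$ that is negative on $P$ and positive outside $O$. Let $f$ be a smooth convex function on $\R$, zero on $(-\infty,0]$ and with positive derivative on $(0,\infty)$. For large $c$, the function $w_1=\beta w+cf(\varphi)$ is strictly plurisubharmonic on $\{|z|<2\}$, and it agrees with $w$ near $P$.

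Now set $w_2=c'(|z|^2-3/2)$. For large $c'$ we have $w_2<w_1-1$ on $\{|z|^2\leq5/4\}$, and $w_2>w_1+1$ on $\{|z|^2=2\}$. Define $\tilde w$ as a regularized maximum of $w_1$ and $w_2$ on $\{|z|^2\leq2\}$, and as $w_2$ elsewhere.
\end{proof}

\section{Shears and extension across a cap}
\label{sec:Shears}
This section contains the analytic core of the paper. We shall use the automorphisms of $\C^n$ given by
\[F_N(z)=(z_1,\ z_2+e^{Nz_1},\ z_3,\dotsc,z_n),\quad N>0,\]
which have Jacobian determinant one. As $N\to\infty$, they converge to the identity with all derivatives on $\{x\leq-t\}$, for every $t>0$.

\begin{proposition}
\label{prop:Shear}
Let $U$ be a ball that cuts a compact set $A$, and set $A'=A\setminus C_U$. Assume that $A'\cap U$ is the zero set of a continuous, non-negative plurisubharmonic function on $U$. Let $u$ be a stable solution defined near $A'$. Then for every $\varepsilon>0$ there is a stable solution $u'$, defined near $A$, such that
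\[|u'-u|\leq\varepsilon\quad\text{on }A\setminus U .\]
\end{proposition}
\begin{proof}
Let $b$ satisfy \eqref{eqn:Stable}, normalized so that $0<b_0\leq b\leq1$ on a compact neighbourhood $L$ of $A'$. By Lemma~\ref{lemma:Maximum}, we can assume that $\varepsilon<1$ is so small that
\[w=u-\varepsilon b\]
is a strict subsolution on $L$. Inside $U$ we write the equation in the form \eqref{eqn:MALocal}. The set $P=A'\cap\{|z|\leq1\}$ satisfies the hypothesis of Lemma~\ref{lemma:Extension}, as one sees by adding $(|z|^2-1)^+$ to the function that defines $A'\cap U$. Let $\tilde w$ and $\kappa$ be given by that lemma.

Choose $\delta>0$ and a relatively compact neighbourhood $D$ of $A$ with smooth boundary, so thin that:
\begin{itemize}
\item $x<-2\delta$ on $\overline D\cap\{|z|=1\}$;
\item $\overline D\setminus C_U$ is contained in the interior of $L$;
\item $\tilde w=w$ near $\overline D\cap\{|z|\leq1,\ x\leq0\}$.
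\end{itemize}
Then
\[E=\overline D\cap\{|z|\leq1,\ x\geq-2\delta\}\]
is a compact subset of $\{|z|<1\}$, and it contains $\overline D\cap C_U$. Next, choose $0<t<\delta$ and $\eta>0$ so small that
\begin{equation}
\label{eqn:Choice}
b_0^{-1}\Bigl(\eta+\frac{2t}\delta+4\kappa t\delta\Bigr)\leq\frac\varepsilon2 .
\end{equation}
We shall decrease $\eta$ once more below. The parameter $N$ is chosen last, and $o(1)$ refers to the limit $N\to\infty$.

\smallskip
\emph{The subsolution}. Let $\beta=\beta(x)$ be a smooth function with values in $[0,1]$, equal to $0$ near $x=-2\delta$ and to $1$ for $x\geq-\delta$. Define a smooth function on $\overline D$ by
\[v_N=\begin{cases}
w&\text{on }\overline D\setminus E,\\
(1-\beta)w+\beta\,(\tilde w\circ F_N+\eta|z|^2)&\text{on }E .
\end{cases}\]
We claim that $v_N$ is a strict subsolution on $\overline D$ for large $N$.

This is clear outside $E$. On $E\cap\{x\leq-\delta\}$, the function $v_N$ converges in $C^2$ to $w+\eta\beta|z|^2$, which is a strict subsolution provided that $\eta$ is small enough. We fix $\eta$ accordingly.

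It remains to consider $E\cap\{x\geq-\delta\}$. There $v_N=\tilde w\circ F_N+\eta|z|^2$ is strictly plurisubharmonic. Let $H_N$ be the complex Hessian of $\tilde w\circ F_N$. Since $F_N$ is holomorphic with Jacobian one,
\begin{equation}
\label{eqn:Jacobian}
\det H_N=\det(\tilde w_{j\bar k})\circ F_N\geq\kappa^{-n}.
\end{equation}
Near the compact set $E\cap\{x\leq0\}$, the function $\tilde w$ is a strict subsolution. By continuity, there is a number $0<\tau<1$, independent of $N$, such that
\begin{equation}
\label{eqn:Margin}
\det(\tilde w_{j\bar k})(z')>e^{-\lambda\tilde w(z')}m(z)\quad\text{for }z\in E\cap\{x\leq0\},\ |z'-z|\leq\tau .
\end{equation}
We distinguish two cases.

Suppose that $|e^{Nz_1}|\leq\tau$. Then $x<0$, and \eqref{eqn:Margin} applies with $z'=F_N(z)$. Using \eqref{eqn:Jacobian} and $\lambda\geq0$, we obtain
\[\det(H_N+\eta I)\geq\det H_N>e^{-\lambda\tilde w\circ F_N}m\geq e^{-\lambda v_N}m .\]

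Suppose instead that $|e^{Nz_1}|\geq\tau$. The differential of $F_N$ maps the vector $(1,-Ne^{Nz_1},0,\dotsc,0)$, whose length is at least $N\tau$, to a unit vector. Hence the smallest eigenvalue of $H_N$ is at most $\kappa/(N\tau)^2$, and
\[\det(H_N+\eta I)\geq\Bigl(1+\frac{\eta N^2\tau^2}{\kappa}\Bigr)\det H_N\geq\kappa^{-n-1}\eta\tau^2N^2 .\]
On the other hand, $e^{-\lambda v_N}m\leq e^{-\lambda\inf\tilde w}\max_Em$, which does not depend on $N$. This proves the claim.

By Proposition~\ref{prop:Dirichlet}, there is a solution $u_N\in C^\infty(\overline D)$, stable in $D$, with $u_N=v_N$ on $\partial D$ and $u_N\geq v_N$. In particular,
\begin{equation}
\label{eqn:Lower}
u_N-u\geq-\varepsilon b\geq-\varepsilon\quad\text{on }A\setminus U .
\end{equation}

\smallskip
\emph{The upper bound}. Consider the compact sets
\[D_t=\overline D\setminus\bigl(E\cap\{x>-t\}\bigr),\quad\Sigma=E\cap\{x=-t\}.\]
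We have $A\setminus U\subset D_t\subset L$ and $\partial D_t\subset\partial D\cup\Sigma$. Set
\[h=u_N-u,\quad M_N=\max_{D_t}h^+ .\]
On $E\cap\{x\leq-t\}$ we have, uniformly,
\begin{equation}
\label{eqn:Close}
\tilde w\circ F_N=u-\varepsilon b+o(1).
\end{equation}
Therefore $h\leq-\varepsilon b_0+\eta+o(1)$ on $\partial D\cap D_t$, and by \eqref{eqn:Choice} this is negative for large $N$. Lemma~\ref{lemma:Maximum} gives
\begin{equation}
\label{eqn:Inner}
M_N\leq b_0^{-1}\max_\Sigma h^+ .
\end{equation}

We estimate $h$ on $\Sigma$ by restricting to holomorphic curves that leave $D$ quickly. Take a point $p\in\Sigma$, and write $F_N(p)=(s_0,\zeta_2,\dotsc,\zeta_n)$; then $\re s_0=-t$ and $|\zeta_2|\leq2$. The curve
\[\gamma(s)=F_N^{-1}(s,\zeta_2,\dotsc,\zeta_n)=(s,\ \zeta_2-e^{Ns},\ \zeta_3,\dotsc,\zeta_n)\]
satisfies $\gamma(s_0)=p$. Consider the compact set
\[\Pi=\{s\in\C\mid-\delta\leq\re s\leq t,\ \gamma(s)\in E\}.\]
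As soon as $e^{Nt}>3$, the set $\Pi$ does not meet the line $\re s=t$, because on that line the second component of $\gamma$ has modulus greater than one. Thus, at every boundary point of $\Pi$ either $\re s=-\delta$ or $\gamma(s)\in\partial D$.

Define a function on $\Pi$ by
\[G(s)=(u_N-\tilde w\circ F_N)(\gamma(s))=u_N(\gamma(s))-\tilde w(s,\zeta_2,\dotsc,\zeta_n).\]
Since $u_N$ is plurisubharmonic, $G_{s\bar s}\geq-\kappa$ in the interior of $\Pi$. Where $\gamma(s)\in\partial D$ we have $G=\eta|\gamma(s)|^2\leq\eta$. Where $\re s=-\delta$ we have $\gamma(s)\in D_t$, so \eqref{eqn:Close} gives $G\leq M_N+\varepsilon+o(1)\leq M_N+1$. We compare $G$ with
\[\Phi(s)=\eta+\frac{M_N+1}\delta\,(t-\re s)+2\kappa\,(t-\re s)(\delta+\re s).\]
This function satisfies $\Phi_{s\bar s}=-\kappa$, and $G\leq\Phi$ on $\partial\Pi$. By the maximum principle, $G\leq\Phi$ on $\Pi$. Moreover, \eqref{eqn:Close} shows that $\tilde w\circ F_N\leq u$ on $\Sigma$ for large $N$. Hence
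\[h(p)\leq G(s_0)\leq\eta+\frac{2t}\delta(M_N+1)+4\kappa t\delta .\]
None of the conditions imposed on $N$ depends on $p$. By \eqref{eqn:Inner} and \eqref{eqn:Choice}, it follows that
\[M_N\leq\frac\varepsilon2+\frac\varepsilon2M_N\leq\frac\varepsilon2+\frac12M_N,\]
that is, $M_N\leq\varepsilon$. Together with \eqref{eqn:Lower}, this shows that $u'=u_N$ has the required properties for large $N$.
\end{proof}

\begin{remark}
The extension $\tilde w$ is not required to satisfy any equation in the cap, and the volume form $\mu$ need not be preserved by the shear. Wherever $F_N$ moves points appreciably, $H_N$ has a very small eigenvalue, and the term $\eta|z|^2$ makes up for both defects.
\end{remark}

\section{Approximation and existence}
\label{sec:Main}
We can now prove our main result. In the following statement the set $Z$ may be empty, which is the most important case; it is included in order to treat exterior domains in Section~\ref{sec:Examples}. We recall that stability is automatic when $\lambda=0$.

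\begin{theorem}
\label{thm:Runge}
Let $K\subset X$ be a plurisubharmonically convex compact set, and suppose that $X$ has a smooth plurisubharmonic exhaustion $\rho$ that is strictly plurisubharmonic outside $K$. Let $Z$ be an open subset of $X$ contained in $K$, and let $u$ be a stable solution of \eqref{eqn:MA} defined near $K\setminus Z$. Then for every $k$ and every $\varepsilon>0$ there is a solution $u'$ on $X\setminus\overline Z$ such that
\[\|u'-u\|_{C^k(K\setminus\overline Z)}<\varepsilon .\]
In particular, if $X$ is Stein, $K$ is holomorphically convex and $\lambda=0$, then every solution defined near $K$ is a limit in $C^\infty(K)$ of solutions defined on $X$.
\end{theorem}
\begin{proof}
We first show that, whenever $A_0=\{\rho\leq R\}$ contains $K$, the function $u$ can be approximated in $C^k(K\setminus Z)$ by stable solutions defined near $A_0\setminus Z$.

Let $O$ be the domain of $u$. Apply Proposition~\ref{prop:Caps} to the neighbourhood $O\cup Z$ of $K$, obtaining balls $U_1,\dotsc,U_r$ and compact sets $A_0\supset\dotsb\supset A_r$. Choose a compact neighbourhood $L\subset O$ of $K\setminus Z$ that meets none of the balls, and set
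\[B_j=(A_j\setminus Z)\cup L .\]
Then $B_r\subset O$. Inside each ball, $B_j$ coincides with $A_j$. So $U_j$ cuts $B_{j-1}$, we have $B_j=B_{j-1}\setminus C_{U_j}$, and $B_j\cap U_j$ is the zero set of a continuous, non-negative plurisubharmonic function. We apply Proposition~\ref{prop:Shear} for $j=r,r-1,\dotsc,1$ in turn. This produces stable solutions, defined near $B_0$, that approximate $u$ uniformly on $L$. By Lemma~\ref{lemma:Savin}, they also approximate $u$ in $C^k(K\setminus Z)$.

Now let $K_0=K$, and let $K_1\subset K_2\subset\dotsb$ be sublevel sets of $\rho$ that contain $K$ and exhaust $X$. Each of them satisfies the hypotheses made on $K$. Starting from $u_0=u$, we obtain by induction stable solutions $u_j$, defined near $K_j\setminus Z$, with
\[\|u_{j+1}-u_j\|_{C^{k+j}(K_j\setminus Z)}<2^{-j-2}\varepsilon .\]
The sequence converges in $C^\infty$ on compact subsets of $X\setminus\overline Z$. Its limit $u'$ satisfies the required estimate, as well as $\omega_{u'}\geq0$ and $\omega_{u'}^n=e^{-\lambda u'}\mu$. The last two conditions imply that $\omega_{u'}>0$.
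\end{proof}

\begin{theorem}
\label{thm:Existence}
Let $X$ be a Stein manifold of dimension $n\geq2$. For every smooth closed real $(1,1)$-form $\chi$, every smooth positive volume form $\mu$ and every $\lambda\geq0$, there is a smooth function $u$ on $X$ such that
\[\chi+\ddb u>0,\quad(\chi+\ddb u)^n=e^{-\lambda u}\mu .\]
\end{theorem}
\begin{proof}
On a closed coordinate ball centred at a point $p$, a large multiple of $|z|^2$ is a strict subsolution. Hence, Proposition~\ref{prop:Dirichlet} gives a stable solution near $p$. Since $X$ is Stein, it has a strictly plurisubharmonic exhaustion, and $\{p\}$ is holomorphically convex. So Theorem~\ref{thm:Runge} applies with $K=\{p\}$ and $Z=\emptyset$.
\end{proof}

In geometric terms, we have obtained the following.
\begin{corollary}
\label{cor:Calabi}
Let $X$ be a Stein manifold of dimension $n\geq2$.
\begin{enumerate}
\item Given a class $a\in H^2(X,\R)$ and a closed real $(1,1)$-form $\varrho$ representing $2\pi c_1(X)$, there is a K\"ahler form in $a$ whose Ricci form is $\varrho$. In particular, $X$ has a Ricci-flat K\"ahler metric if and only if $c_1(X)=0$ in $H^2(X,\R)$.
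\item If $\Psi$ is a nowhere vanishing holomorphic $n$-form on $X$, every class in $H^2(X,\R)$ contains the K\"ahler form of a metric for which $\Psi$ is parallel and whose holonomy is exactly $\SU(n)$.
\item For every $\lambda>0$, there is a K\"ahler form $\omega$ on $X$ with $\Ric(\omega)=\lambda\omega$.
\end{enumerate}
\end{corollary}
\begin{proof}
The Dolbeault groups $H^{0,1}(X)$ and $H^{0,2}(X)$ vanish. Hence every real class of degree two is represented by a closed real $(1,1)$-form, and every exact real $(1,1)$-form is $\ddb$ of a function. In particular, $\varrho=\Ric(\mu)$ for some volume form $\mu$. The first statement follows from \eqref{eqn:Ricci} and Theorem~\ref{thm:Existence}, with $\chi\in a$ and $\lambda=0$.

For the second, take $\mu=i^{n^2}\Psi\wedge\overline\Psi$ and $\lambda=0$. For any solution the form $\Psi$ is holomorphic of constant norm, hence parallel, and the holonomy is contained in $\SU(n)$. Holomorphic volume forms are all locally equivalent. So near a point $p$ there is a solution isometric to a piece of Calabi's metric on the canonical bundle of $\C\mathbb{P}^{n-1}$ \cite{Calabi}, which has holonomy $\SU(n)$. That metric is real analytic, so its curvature and finitely many covariant derivatives at $p$ span a space of endomorphisms of dimension $n^2-1$. The dimension of this span cannot drop under a perturbation that is small in $C^k$, for $k$ large. We conclude by applying Theorem~\ref{thm:Runge} with $K=\{p\}$.

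For the third, take any volume form $\mu$, and set $\chi=\lambda^{-1}\Ric(\mu)$. Then \eqref{eqn:Ricci} reads $\Ric(\omega_u)=\lambda\omega_u$.
\end{proof}

In dimension two, the second statement says that every Stein surface with a holomorphic symplectic form is hyperk\"ahler. The method also applies in the presence of compact subvarieties, for instance to crepant resolutions of isolated singularities.
\begin{corollary}
\label{cor:OneConvex}
Let $(X,\chi)$ be a K\"ahler manifold with a smooth plurisubharmonic exhaustion that is strictly plurisubharmonic outside a compact set. For every volume form $\mu$, there is a K\"ahler form $\chi+\ddb u$ whose Ricci form is $\Ric(\mu)$. In particular, if the canonical bundle is trivial, every K\"ahler class contains a Calabi-Yau metric.
\end{corollary}
\begin{proof}
Let $K$ be a sublevel set outside which the exhaustion is strictly plurisubharmonic, and let $D$ be a relatively compact neighbourhood of $K$ with smooth boundary. Multiplying $\mu$ by a small constant does not change $\Ric(\mu)$, and it makes $v=0$ a strict subsolution on $\overline D$, with $\lambda=0$. Now apply Proposition~\ref{prop:Dirichlet} and Theorem~\ref{thm:Runge}.
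\end{proof}

\begin{remark}
Theorem~\ref{thm:Existence} is false for $\lambda<0$. Indeed, the Schwarz lemma for volume forms \cite{Kobayashi} shows that $\C^n$ has no K\"ahler-Einstein metric with negative constant, complete or not.
\end{remark}
\begin{remark}
Some convexity at infinity is also needed. Let $(Y,\chi)$ be a compact K\"ahler manifold, and let $X$ be the complement of a point. A function $u$ on $X$ with $\omega_u>0$ extends to a $\chi$-plurisubharmonic function on $Y$, and therefore $\int_X\omega_u^n\leq\int_Y\chi^n$ (see \cite{GuedjZeriahi}). So for $\lambda=0$ there is no solution if $\mu$ has infinite mass.
\end{remark}

\section{Examples}
\label{sec:Examples}
We conclude with three applications: one to $\C^n$, and two to the contact geometry that motivated this work.

\subsection{A universal metric on $\C^n$}
Non-flat entire solutions of
\begin{equation}
\label{eqn:Entire}
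\det(u_{j\bar k})=1
\end{equation}
are known from special constructions, see e.g.\ \cite{LeBrun,He,Li,Szekelyhidi}. By Theorem~\ref{thm:Runge}, entire solutions are in fact dense among the solutions defined near any polynomially convex compact set. One can even approximate all local solutions at once.
\begin{corollary}
There is a smooth, strictly plurisubharmonic solution $u$ of \eqref{eqn:Entire} on $\C^n$ whose translates approximate, in $C^\infty$ on the closed unit ball, every solution defined near that ball.
\end{corollary}
\begin{proof}
Let $v_1,v_2,\dotsc$ be a dense sequence of such local solutions, in which each term occurs infinitely often, and let $u_0=|z|^2$. Choose inductively closed balls $B_j$, centred at the origin and exhausting $\C^n$, and closed unit balls $B_j'$ with centres $a_j$, in such a way that $B_j'\subset B_{j+1}\setminus B_j$. The union of two disjoint closed balls is polynomially convex. By Theorem~\ref{thm:Runge}, there is an entire solution $u_j$ that is $2^{-j}$-close in $C^j$ to $u_{j-1}$ on $B_j$, and to $v_j(\,\cdot-a_j)$ on $B_j'$. The limit of the $u_j$ has the required property.
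\end{proof}
Every Ricci-flat K\"ahler metric is locally given by a solution of \eqref{eqn:Entire}. Thus, up to scale and to an arbitrarily small error, this single metric on $\C^n$ contains a neighbourhood of every point of every Calabi-Yau $n$-fold.

\subsection{Einstein-Sasaki structures}
If $X$ has a K\"ahler-Einstein metric with constant $2n+2$, the unit circle bundle in the canonical bundle $K_X$ has an Einstein-Sasaki structure. Its Riemannian cone is Calabi-Yau, and it is biholomorphic to the complement of the zero section in $K_X$. The construction is local on $X$, so it does not require completeness (see \cite[Chapter~11]{BoyerGalicki}). From Corollary~\ref{cor:Calabi} we obtain:
\begin{corollary}
Let $X$ be any Stein manifold of dimension at least two. Then the circle bundle of $K_X$ has an Einstein-Sasaki structure, and the complement of the zero section in $K_X$ has a conical Calabi-Yau metric. The K\"ahler reduction of this cone by the rotation of the fibres is $X$.
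\end{corollary}
In the language of \cite{ContiFino}, these are contact $\SU(n)$-structures whose spinor is a real Killing spinor.

\subsection{Contact hypersurfaces}
Let $M$ be a compact real analytic manifold of dimension $2n-1$, with a real analytic $\SU(n-1)$-structure $(\alpha,F,\Omega)$ such that
\[d\alpha=-2F,\quad d(\alpha\wedge\Omega)=0;\]
equivalently, the structure is contact and its spinor is generalized Killing. By \cite{ContiFino}, $M$ is a real analytic hypersurface in a Calabi-Yau manifold $W$, whose K\"ahler form $\omega$ and complex volume $\Psi$ restrict to $F$ and $\alpha\wedge\Omega$. The kernel of $\alpha$ is the complex tangent space of $M$, so $M$ is strictly pseudoconvex. We show that, up to a small error, the metric extends outwards as far as the complex structure and the complex volume do.

\begin{corollary}
Suppose that $W$ is an open subset of a complex manifold $X$ with a smooth plurisubharmonic exhaustion $\rho$, such that $M=\{\rho=0\}$ and $\rho$ is strictly plurisubharmonic on $\{\rho\geq0\}$. Suppose also that $\Psi$ extends to a nowhere vanishing holomorphic form near $\{\rho\geq0\}$. Then there is a sequence of Calabi-Yau metrics with complex volume $\Psi$, all defined on a fixed neighbourhood of $\{\rho\geq0\}$, that converges to $\omega$ in $C^\infty$ near $M$.
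\end{corollary}
\begin{proof}
We first show that $\omega$ has a potential near $M$. Write $\ddb=dd^c$. There is a real analytic function $u_0$, vanishing on $M$, such that $d^cu_0$ pulls back to $-\alpha/2$. Then $\omega-dd^cu_0$ pulls back to zero on $M$. If $\varphi$ is a real analytic local potential of this form, the pullback of $d^c\varphi$ to $M$ is closed. So locally $\varphi|_M$ is the real part of a real analytic CR function, the differential of whose imaginary part is the pullback of $2d^c\varphi$. This CR function extends holomorphically. Subtracting the real part of the extension, we obtain a local potential that vanishes on $M$ together with its differential. Such a potential is unique, because a pluriharmonic function with zero Cauchy data vanishes. Hence the local potentials glue, and $\omega=\ddb u$ near $M$.

Now take $\chi=0$ and $\lambda=0$. For small $\delta>0$, choose a volume form $\mu$ on $X$ that agrees on $\{\rho>-2\delta\}$ with the constant multiple of $i^{n^2}\Psi\wedge\overline\Psi$ that equals $\omega^n$ near $M$. The statement follows from Theorem~\ref{thm:Runge}, with $K=\{\rho\leq\delta\}$ and $Z=\{\rho<-\delta\}$.
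\end{proof}
\begin{remark}
If $\rho$ has no critical points on $\{\rho\geq0\}$, this region is diffeomorphic to the half cone $M\times[1,\infty)$. The approximating metrics induce generalized Killing spinors on $M$ that converge to the given one. What is kept fixed here is the complex structure, together with the complex volume; we do not claim that the induced structures are exactly contact, nor that the K\"ahler forms coincide with the conical symplectic form.
\end{remark}

\end{document}
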